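\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\Lp}{\mathcal L}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\1}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Quantum Diffusion for the Random Phase Kicked Rotor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quantum kicked rotor with independent uniform phases on $\Z^d$, $d\ge3$, is diffusive when the kicks are strong. Its mean square displacement is asymptotic to $Dt$ with $0<D<\infty$, and its spectrum is purely absolutely continuous. The volume is infinite, the disorder does not depend on time, and the kick strength is fixed as $t\to\infty$. This is the kind of metallic behaviour for which the supersymmetric hyperbolic sigma model, and with it reinforced random walks, serve as simplified models. The argument attaches an electrical network to a scattering matrix, shows that it evolves by Kirchhoff's rules up to a small martingale, and treats rare regions by an induction on scales.
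\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting and main result}
Fix $K>0$, and let $S_0$ be the Fourier multiplier $\exp(-iK\sum_j\cos p_j)$ on $\ell^2(\Z^d)$. It is a symmetric unitary matrix, with $|S_0(0,x)|=\prod_j|J_{x_j}(K)|$, where the $J_n$ are the Bessel functions. Let $(w_x)_{x\in\Z^d}$ be independent and uniform on the unit circle, and let $W=\operatorname{diag}(w)$. The \emph{random phase kicked rotor} is the unitary operator
$$U=WS_0 .$$
It alternates a free lattice Schr\"odinger evolution with a random potential, which is the same at every step. It is a standard discrete time version of the Anderson model \cite{fgp}, in which large $K$ means a long mean free path. Its mean square displacement is
$$M(t)=\E\sum_x\|x\|_2^2\,|U^t(x,0)|^2 .$$

Disertori, Spencer and Zirnbauer \cite{dsz} proved that the supersymmetric hyperbolic sigma model is delocalized at low temperature in dimension $d\ge3$. This led to transience, at weak reinforcement, of the vertex-reinforced jump process (Sabot and Tarr\`es \cite{st}) and of the edge-reinforced random walk (Disertori, Sabot and Tarr\`es \cite{dst}). The hyperbolic model is a simplification of the sigma models which describe disordered quantum systems, the kicked rotor among them \cite{az}. The question behind it is whether these systems diffuse for all times.

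Localization is known for closely related unitary models near the identity \cite{hjs}. Diffusion has been proved in joint limits of long time and weak coupling \cite{esy,bdh}, for band matrices whose width grows with the volume \cite{yy,dyyy}, and for disorder that fluctuates in time \cite{kang}. The closest result at fixed static disorder is the recent preprint \cite{oai}, which obtains an interval of purely absolutely continuous spectrum for the Anderson model with weak uniform disorder in $d\ge3$. Absolute continuity does not determine the rate of spreading, and we know of no earlier proof of diffusion as $t\to\infty$ for a fixed model of this kind.

\begin{theorem}\label{thm:diff}
For all $d\ge1$ and $K>0$ the limit $D=\lim_{t\to\infty}M(t)/t$ exists, and $D\le dK^2/2$. For $d\ge3$ there is $K_c(d)$ such that, if $K\ge K_c(d)$, then
$$D\ge(1-K^{-1/4})\,dK^2/2 .$$
\end{theorem}

\begin{theorem}\label{thm:ac}
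For $d\ge3$ and $K\ge K_c(d)$, the spectrum of $U$ is a.s.\ purely absolutely continuous.
\end{theorem}

We do not prove that the rescaled position is Gaussian, and we do not treat the Hamiltonian Anderson model.

As in \cite{dsz,dst}, the proof combines Ward identities, effective conductances and an induction on scales. It uses none of the results quoted above, but several ideas have precedents. Averaging by analyticity is Lloyd's method for Cauchy potentials \cite{lloyd}; a similarity between that model and the hyperbolic one is the subject of \cite{sabot}. Eliminating sites one at a time to obtain martingales and monotonicity is modelled on the work of Sabot and Zeng \cite{sz} and Poudevigne \cite{poud} on reinforced processes. Controlling a noisy Gaussian elimination by a matrix martingale is an idea of Kyng and Sachdeva \cite{ks}. The treatment of rare regions is in the tradition of Fr\"ohlich and Spencer \cite{fs}.

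Both theorems follow from estimates on $\Gamma(w)=S_0(1-WS_0)^{-1}$. For $0\le r<1$ define the conductivity
$$\sigma(r)=\tfrac12(1-r^2)^2\sum_y y_1^2\,\E|\Gamma_{0y}(rw)|^2,\qquad\text{so that }\sigma(0)=K^2/4 .$$
For $|z|<1$, let $\gamma(z)$ be the value of $\Gamma_{00}(zw)$ when $w_0$ is replaced by $0$. It is analytic, and $|\gamma|\le1$ by Lemma \ref{ward} below.

\begin{theorem}\label{thm:sigma}
{\bf(i)} The function $\sigma$ is nonincreasing. If $d\ge3$ and $K\ge K_c(d)$, then moreover

{\bf(ii)} $\sigma(r)\ge(1-K^{-1/4})K^2/4$ for all $r<1$;

{\bf(iii)} $\inf_{0<r<1}\E[(1-|\gamma(r)|^2)^\eps]\to1$ as $\eps\downarrow0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
Expand $\Gamma(rw)$ in powers of $r$ and average over a common rotation of the phases. By cubic symmetry,
$$2d\,\sigma(r)=(1-r^2)^2\sum_{t\ge0}r^{2t}M(t+1).$$
Let $D=2d\lim_{r\uparrow1}\sigma(r)$. Karamata's theorem gives $\sum_{t\le T}M(t)=(D+o(1))T^2/2$.

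On translation covariant operators, the norm $A\mapsto(\E\|A\1_0\|^2)^{1/2}$ is invariant under left and right multiplication by $U$. Apply it to the commutators of $U^t$ with the coordinates. The Leibniz rule gives $|\sqrt{M(t+s)}-\sqrt{M(t)}|\le\sqrt{M(s)}$. In particular $M(s)\le2M(t+s)+2M(t)$, and averaging over $t\le s$ shows that $M(s)=O(s)$. Hence $M(t+s)-M(t)=O(\sqrt{st})$ for $s\le t$. Averaging over $s\le\eps t$ and letting $\eps\downarrow0$, we get $M(t)/t\to D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
We have $(1-zU)^{-1}(0,0)=(1-zw_0\gamma(z))^{-1}$. So the absolutely continuous part of the spectral measure of $\1_0$ has mass
$$\int_0^{2\pi}\frac{1-|\gamma(e^{i\phi})|^2}{|1-e^{i\phi}w_0\gamma(e^{i\phi})|^2}\,\frac{d\phi}{2\pi}.$$
By (iii) and rotation invariance, the radial limit satisfies $|\gamma(e^{i\phi})|<1$ a.s. As $\gamma$ does not depend on $w_0$, the integrand has mean $1$. The mass is therefore $1$ a.s., and the same holds at every site.
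\end{proof}

\paragraph{\bf Notation and conventions}
We write $|x|$ for the supremum norm, $Q(x,r)=\{y:|y-x|\le r\}$ and $Q_r=Q(0,r)$. The forward gradient on $\Z^d$ is $\nabla$, and $\preceq$ is the order of quadratic forms. The letter $C$ denotes positive constants that depend at most on $d$. Except in the proof of Theorem \ref{thm:sigma}(i), $d\ge3$ and $K$ is large.

\subsection{Organization of the paper}
Section \ref{sketch} defines the networks and the scales, and states the Ward identities and the main conductance estimate. Section \ref{good} shows that networks are local and that good cubes can be glued. Section \ref{induction} carries out the induction and proves Theorem \ref{thm:sigma}. The Ward identities are proved in Section \ref{sec:ward}, and the conductance estimate in Section \ref{sec:kir}.

\section{Introduction to the Proof}\label{sketch}
\subsection{Networks and Ward identities}
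A \emph{network} is a symmetric unitary matrix $S$ on $\ell^2(\La)$, with $\La\subset\Z^d$. The sites of $\La$ are called \emph{open}. We set
$$P_{xy}=|S_{xy}|^2,\qquad c_x=1-P_{xx}=\sum_{y\ne x}P_{xy},\qquad \En(f)=\frac12\sum_{x,y}P_{xy}|f_x-f_y|^2 .$$
Given complex numbers $|w_x|\le1$, let $\Theta=\operatorname{diag}\sqrt{1-|w|^2}$ and
$$\Gamma(w)=S(1-WS)^{-1},\qquad S(w)=-\overline W+\Theta\,\Gamma(w)\,\Theta .$$
The arguments of the $w_x$ will be independent and uniform. Finitely many moduli will equal $1$, and the others will be bounded away from $1$. The inverse then exists a.s., since the determinant to be inverted is a nonzero polynomial in the unimodular $w_x$. Changing $w_z$ from $0$ to $w$ has the effect
\begin{equation}\label{update}
\Gamma_{xy}\longmapsto\Gamma_{xy}+\zeta\,\Gamma_{xz}\Gamma_{zy},\qquad\zeta=\frac{w}{1-w\Gamma_{zz}} .
\end{equation}

To \emph{close} a finite set $Z\subset\La$ means to take $|w|=1$ on $Z$ and $w=0$ elsewhere, and to restrict $S(w)$ to $\La\setminus Z$. By \eqref{update} this can be done one site at a time, in any order.

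\begin{lemma}\label{ward}
The matrix $S(w)$ is symmetric and unitary, and $\E\Gamma_{xy}(w)=S_{xy}$ if $|w_x|,|w_y|<1$. Closing $Z$ produces a network $S'$, and for $y\notin Z$,
\begin{equation}\label{leak}
\E\sum_{x\notin Z}|S'_{xy}-S_{xy}|^2=\sum_{z\in Z}P_{zy}.
\end{equation}
\end{lemma}

\begin{lemma}\label{wardp}
For finitely supported $f$, the energy $\En(f)$ in $S(w)$ is a superharmonic function of each $w_z$, continuous on the closed disc.
\end{lemma}

Lemma \ref{wardp} will bound $\sigma(r)$ from below by the conductivity of a network in which almost all sites have been closed.

\subsection{Estimates on effective conductances}
For finite $V\subset\La$, let $\Lp_V$ be the restriction of $1-P$ to $V\times V$, and let $g=g_V=\Lp_V^{-1}$. Functions on $V$ are extended by $0$, so that $\En(f)=\lan f,\Lp_Vf\ran$. With $p_x(y)=\1_{y\ne x}P_{xy}/c_x$, we have
\begin{equation}\label{gexp}
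g(x,y)=\frac{\1_{x=y}}{c_x}+\1_{x\ne y}\frac{P_{xy}}{c_xc_y}+\lan p_x,gp_y\ran .
\end{equation}
For $\mu\ge0$, bounding the spectral radius of $g\operatorname{diag}(\mu)$ by its largest row sum gives
\begin{equation}\label{hardy}
\sum_x\mu_xf_x^2\le\max(g\mu)\,\En(f).
\end{equation}

\begin{definition}
The pair $(S,V)$ is \emph{$\de$-flat} if $\Lp_V$ is invertible and $g_V(x,y)\le\de$ for all $x\ne y$. It is \emph{$(\sigma,a)$-conducting} if for every $f$ supported in $V$ there is $F\in\ell^2(\Z^d)$ with
$$\sigma\|\nabla F\|_2^2+a^{-1}\sum_{x\in V}c_x|F_x-f_x|^2\le\En(f).$$
\end{definition}

Both properties pass to subsets of $V$. In a $\de$-flat pair, for $x\ne y$ in $V$,
\begin{equation}\label{flat}
P_{xy}\le\de c_xc_y,\qquad g(x,x)-1/c_x=\lan p_x,gp_x\ran\le\de .
\end{equation}

The next proposition says that closing sites in a flat network amounts to eliminating them by Kirchhoff's rules, and that it improves flatness between distant sites.

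\begin{proposition}\label{kirchhoff}
There is an absolute constant $\kappa\in(0,1/10)$ such that the following holds for small $\de$. Let $(S,V)$ be $\de$-flat with $\log|V|\le\de^{-\kappa}$. Close $Z\subset V$, and let primes refer to the new network and to $V'=V\setminus Z$. With probability at least $1-\exp(-\de^{-\kappa})$:
\begin{enumerate}
\item[(a)] $|c'_x/c_x-1|\le\de^{2/5}$ for all $x\in V'$;
\item[(b)] $\En'(f)\ge(1-\de^{2/5})\min\En(\tilde f)$ for all $f$ on $V'$, where the minimum is over extensions $\tilde f$ of $f$ to $V$;
\item[(c)] $g'(x,y)\le\de^{-1/100}g(x,y)+\de^{7/5}$ for all $x\ne y$ in $V'$.
\end{enumerate}
Further, fix $u\in\ell^2(\La)$, and let $u'$ result from applying $u\mapsto(u_x+\zeta u_zS_{zx})_{x\ne z}$, with the current network $S$, at each closing. Then $\E\|u'\|^2=\|u\|^2$ and, with probability at least $1-\de^{1/100}$,
\begin{enumerate}
\item[(d)] $|u'_x-u_x|^2\le\de^{0.97}c_x\|u\|^2$ for all $x\in V'$.
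\end{enumerate}
\end{proposition}

By (a) and (b), a $(\sigma,a)$-conducting pair becomes $((1-\de^{2/5})\sigma,2a)$-conducting.

\subsection{Scales and good cubes}
Let $b_1=b_1(d)$ be the integer given by Lemma \ref{glue}, and let $b=2000\,d\,b_1$. Put
$$\de_k=K^{-(6/5)^k},\qquad a_k=\lceil K\rceil^{b^{k+1}},\qquad L_k=a_{k+1},\qquad s_{k+1}=a_k^{20b_1}.$$
For each $k\ge1$, give every site a \emph{mark of level $k$} with probability $\theta_k=(2s_k+1)^{-d}/8$, independently of everything else. Let $\La_0=\Z^d$. Let $\La_k$ consist of the sites of $\La_{k-1}$ which carry a mark of level $k$ and have no other such mark within distance $s_k$. Thus $\La_k$ is $s_k$-separated, and $\Pb(0\in\La_k)\ge\prod_{l\le k}(\theta_l/2)\ge1/a_k$.

Given deterministic finite sets $B_1\supset\dots\supset B_k$, start from $S_0$ and close $(\La_{l-1}\setminus\La_l)\cap B_l$ for $l=1,\dots,k$. We call the result a \emph{standard network of level $k$}.

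For $k\ge0$ let $k'=j+1$, where $j$ is the least integer with $\de_j\le L_k^{-2000d}$. The induction runs along $\mathcal K=\{0,0',0'',\dots\}$. Let $\lambda_0=1-K^{-1/3}$ and $\lambda_{k'}=(1-\de_k^{1/3})\lambda_k$, so that $\lambda_k\ge1-K^{-1/4}$.

\begin{definition}\label{def:good}
Let $k\in\mathcal K$. The \emph{local network} at $x$ is the standard network $S$ of level $k$ with all $B_l=Q(x,2L_k)$. With $V=\La_k\cap Q(x,L_k)$, we say that $Q(x,L_k)$ is \emph{$k$-good} if
\begin{enumerate}
\item $(S,V)$ is $\de_k$-flat and $(\lambda_kK^2/4,a_k)$-conducting;
\item $c_y\ge\exp(-\de_k^{-1/10})$ for all $y\in V$;
\item each cube of radius $a_k$ in $Q(x,L_k)$ contains some $y\in V$ with $c_y\ge\lambda_k$.
\end{enumerate}
\end{definition}

\section{Estimates on good cubes}\label{good}
\subsection{Range}
For finite $B$ let
$$\tau_B(S,R)=\sum_{x\in B\cap\La}\ \sum_{|y-x|>R}P_{xy}.$$
We call $\sum_{y\in A}P_{xy}$ the mass of row $x$ on $A$.

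\begin{lemma}\label{holes}
Let $S'$ be obtained by closing $Z\subset B\cap\La$.

{\bf(i)} For open $x\in B\setminus Z$, the mean mass of row $x$ of $S'$ at distance more than $R$ from $Z\cup\{x\}$ is at most $\tau_B(S,R)$.

{\bf(ii)} Join points of $Z$ at distance at most $R$. If the components have diameter at most $h$, then $\E\tau_B(S',h+2R)\le2|B|\tau_B(S,R)$.
\end{lemma}

\begin{proof}
Lemma \ref{ward} gives $\E P'_{xy}\le P_{xy}+\sum_{z\in Z}P_{zy}$, whence (i). For (ii), first close the components within distance $R$ of $x$, and apply (i). The sites covered by (i) include the rest of $Z$ and the complement of $Q(x,h+2R)$. Then close the rest of $Z$ and apply \eqref{leak}.
\end{proof}

\begin{lemma}\label{range}
Let $S$ be a standard network of level $k$, with $B_1\subset B$ and $\log|B|\le\de_k^{-1/2}$. Then $\E\tau_B(S,a_k)\le e^{-2/\de_k}$.
\end{lemma}

\begin{proof}
Consider one thinning, with parameters $s,\theta$, acting in $B'\subset B$ on a given network $S$. Let $S'$ be the result. We claim that for integers $t\ge1$,
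\begin{equation}\label{onethin}
\E\tau_B(S',R')\le C|B|\big(\tau_B(S,R)+R'^de^{-t}\big),\qquad R'=Ct(R+ts)/\theta .
\end{equation}

Fix an open $x\in B$, and keep it open throughout. Put $\rho=R+ts$. For $i\ge1$, let $A_i$ be the smallest set which contains $Q(x,i\rho)$ and contains $Q(y,s)$ for each of its marked points $y$. Counting chains of marks shows that $A_i\subset Q(x,i\rho+ts)$ except with probability $C(i\rho)^de^{-t}$.

The marks in $A_i$ determine which sites of $A_i$ are to be closed. Close these, and let $m_i$ be the mean mass of row $x$ on $B'\setminus A_i$. By Lemma \ref{holes}(i), its mean mass outside $Q(x,(i+1)\rho)$ is at most $\beta:=\tau_B(S,R)+CR'^de^{-t}$, as long as $i\rho\le R'$.

A site $y\notin A_i$ has no revealed mark within distance $s$. It is therefore an isolated mark with conditional probability at least $\theta/2$. By Lemma \ref{ward} and Jensen's inequality, the conditional mean of $P_{xy}$ cannot decrease at a site $y$ which stays open. The total mass is $1$, so
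$$m_{i+1}\le m_i-\tfrac\theta2(m_i-\beta).$$
Thus $m_i\le e^{-t}+\beta$ for $i=\lceil2t/\theta\rceil+1$. By \eqref{leak}, the remaining closings add at most $m_i$ to the mean mass outside $Q(x,(i+1)\rho)$. This proves \eqref{onethin}.

Now iterate \eqref{onethin} with $t=\lceil3/\de_k\rceil$. The bound $|J_n(K)|\le(K/2)^n/n!$ gives $\tau_B(S_0,10tK)\le C|B|e^{-t}$. After $k$ steps the radius is at most $10Kt^{2k+1}\prod_{l\le k}s_l^{d+2}\le a_k$, and the bound is at most $(C|B|)^{k+2}a_k^de^{-t}\le e^{-2/\de_k}$.
\end{proof}

\subsection{Decay of the Green function}
\begin{lemma}\label{nash}
Let $a$ be large and let $(S,V)$ be $(1,a)$-conducting. Assume that $P_{xy}\le c_xc_y$ for $x\ne y$ in $V$, and that $\tau_V(S,a)\le a^{-20}\min_Vc^2$. Then $g_V(x,y)\le a^{-2}$ whenever $|x-y|\ge a^{10}$.
\end{lemma}

\begin{proof}
We use Nash's method. Let $T_t$ be the semigroup of the walk which jumps at rate $1$ according to $p$ and is killed outside $V$. It is reversible for $c$. Let $\varphi_x=p_x/c$ and $v=T_t\varphi_x$, so that $0\le v\le1$ and $\sum cv\le1$. Take $F$ associated with $v$. For $0<\alpha\le1$, H\"older's inequality and the Sobolev inequality $\|F\|_6\le C\|\nabla F\|_2$ give
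$$\sum cv^2\le\alpha+2a\En(v)+2\sum_{v>\alpha}cF^2\le\alpha+Ca\,\alpha^{-2/3}\En(v).$$
Choose $\alpha=\frac12\sum cv^2$. Since $\partial_t\sum cv^2=-2\En(v)$, we get $\sum cv^2\le C(a/t)^{3/2}$.

In \eqref{gexp}, write $\lan p_x,gp_y\ran=\int_0^\infty\lan p_x,T_t\varphi_y\ran dt$. By the Cauchy--Schwarz inequality, the times $t\ge a^8$ contribute at most $Ca^{-5/2}$. Before time $a^8$, except with probability $Ca^{-12}$, the walk makes at most $3a^8$ jumps, all of length at most $a$. It then stays in a region where $\varphi_y\le a^{-20}$. These times contribute at most $Ca^{-4}$. Finally $P_{xy}/(c_xc_y)\le a^{-20}$.
\end{proof}

\subsection{Gluing}
The next lemma is deterministic, and the size of $Q$ in it is arbitrary.

\begin{lemma}\label{glue}
There is an integer $b_1=b_1(d)$ with the following property. Let $a$ be large, $L\ge a^{20b_1}$, $1\le\sigma\le a$ and $1/a\le\de\le1$. Let $Q$ be a cube, $Q^+$ its $3L$-neighbourhood and $c_*=\min_{\La\cap Q^+}c$. Assume that $c_*\ge e^{-\sqrt a}$ and $\tau:=\tau_{Q^+}(S,a)\le c_*^2/L$.

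For each $x\in L\Z^d$ within distance $2L$ of $Q$, assume that $(S,\La\cap Q(x,L))$ is $\de$-flat and $(\sigma,a)$-conducting, and that each cube of radius $a$ in $Q(x,L)$ contains an open site with $c\ge1/2$.

Then $(S,\La\cap Q)$ is $2\de$-flat and $((1-1/a)\sigma,a^{b_1})$-conducting.
\end{lemma}

\begin{proof}
The integer $b_1$ is chosen larger than all the exponents below. Tile $\Z^d$ by cubes of radius $a$, called cells. In each cell near $Q$ choose an open site with $c\ge1/2$, and let $f^\flat(x)$ be the value of $f$ at the chosen site of the cell of $x$. Let $\En_U$ denote the part of $\En$ coming from pairs of sites in $U$.

Let $\varphi$ be supported in one of the cubes $Q(x,L)$, and let $\Phi$ be given by the conducting property. The Poincar\'e inequality in each cell shows that, for a cube $U$ of cells inside $Q(x,L)$,
\begin{equation}\label{cell}
\sum_{U\cap\La}c|\varphi-\varphi^\flat|^2+\sum_U\big(|\nabla\varphi^\flat|^2+|\Phi-\varphi^\flat|^2\big)\le a^C\En(\varphi),
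\end{equation}
where only gradients along edges of $U$ are counted. Next, let $|f|\le1$, and let $0\le\chi\le1$ be $(2/s)$-Lipschitz and vanish within distance $a$ of the complement of $U$. Then
\begin{equation}\label{cutoff}
\En(\chi f)^{1/2}\le\En_U(f)^{1/2}+\frac{Ca}{s}\Big(\sum_{U\cap\La}c|f|^2\Big)^{1/2}+C\tau^{1/2}.
\end{equation}

\emph{Step 1: a crude Poincar\'e inequality.}
Let $U_1\subset\dots\subset U_a$ be cubes of cells around a given cell, whose radii increase by $s=(2a+1)a^{C_1}$ at each step. Put
$$\mathcal R_l(f)=\sum_{U_l\cap\La}c|f-f^\flat|+\sum_{U_l}\|\nabla f^\flat\|_1.$$
Suppose first that $f$ takes values in $\{0,1\}$, and let $f_0$ be the majority value of $f^\flat$ in $U_{l+1}$. The $\ell^1$ Poincar\'e inequality gives $\sum_{U_{l+1}\cap\La}c|f-f_0|^2\le Cas\,\mathcal R_{l+1}$. Apply \eqref{cell} and \eqref{cutoff} to $\chi(f-f_0)$, where $\chi=1$ on $U_l$:
$$\mathcal R_l\le a^C(\En_{U_a}(f)+\tau)+a^Cs^{-1}\mathcal R_{l+1}.$$
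Choose $C_1$ so that the last coefficient is at most $1/2$, and iterate. We obtain $\mathcal R_1\le a^C(\En_{U_a}(f)+\tau+2^{-a})$. But $\mathcal R_1$ is either $0$ or at least $c_*$, so in fact $\mathcal R_1\le a^C\En_{U_a}(f)$. Integrating over level sets, we get for every real $f$
\begin{equation}\label{coarea}
\mathcal R_1(f)\le a^C\sum_{x,y\in U_a}P_{xy}|f_x-f_y| .
\end{equation}
In particular
\begin{equation}\label{crude}
|\nabla f^\flat|^2\le a^C\En_{U_a}(f)\quad\text{on the central cell.}
\end{equation}

Now let $f$ be supported in $\La\cap Q$, and put $X=\sum c(f-f^\flat)^2$. Apply \eqref{coarea} to $(f-f_z)^2$, where $z$ is the chosen site of the central cell. Use the Cauchy--Schwarz inequality and \eqref{crude}, and sum over cells. This gives $X\le a^C\En(f)^{1/2}(X+\En(f))^{1/2}$, so
\begin{equation}\label{penalty}
X\le a^C\En(f).
\end{equation}

\emph{Step 2: the sharp constant for averaged gradients.}
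Let $h=a^{C_2}$, with $C_2$ large. Let $U$ be a cube of radius $h^3$ and let $U^+$ be its $3h^2$-neighbourhood. We claim that for unit vectors $e$,
\begin{equation}\label{avg}
\sigma\Big(\frac1{|U|}\sum_Ue\cdot\nabla f^\flat\Big)^2\le\Big(1+\frac{a^C}h\Big)\frac{\En_{U^+}(f)}{|U|}.
\end{equation}
By homogeneity it suffices to bound the left side by $1+a^C/h$ when $\En_{U^+}(f)\le|U|$.

Take $\varphi=\chi e^{if/h}$, where $\chi=1$ within distance $h^2$ of $U$. By \eqref{cutoff} with $s=h^2$, we have $\En(\varphi)\le(1+a^C/h)|U|/h^2$. Let $\Phi$ be associated with $\varphi$, taking real and imaginary parts separately, and let $\psi=e^{if^\flat/h}$. By \eqref{cell} and \eqref{crude}, the $\ell^2$ norms of $\Phi-\psi$ and $\nabla f^\flat/h$ over the $1$-neighbourhood of $U$ are at most $a^C|U|^{1/2}/h$. Summation by parts and the inequality $|\sin t-t|\le t^2$ now give
$$\sum_U\Im(\bar\psi\,e\cdot\nabla\Phi)=\sum_U\Im(\bar\psi\,e\cdot\nabla\psi)+O\Big(\frac{a^C|U|}{h^2}\Big)=\frac1h\sum_Ue\cdot\nabla f^\flat+O\Big(\frac{a^C|U|}{h^2}\Big).$$
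The left side is at most $(|U|\En(\varphi)/\sigma)^{1/2}$ in absolute value. This proves \eqref{avg}.

Let $F(x)$ be the average of $f^\flat$ over $Q(x,h^3)$. Summing \eqref{avg} over all translates gives $\sigma\|\nabla F\|_2^2\le(1+a^C/h)\En(f)$. Also $\|F-f^\flat\|_2^2\le Ch^6\|\nabla f^\flat\|_2^2$. With \eqref{crude} and \eqref{penalty}, this yields the conducting property.

\emph{Step 3: flatness.}
The bound $P_{xy}\le c_xc_y$ follows from \eqref{flat} for nearby sites, and from the bound on $\tau$ otherwise. The proof of Lemma \ref{nash}, with $a^{b_1}$ in place of $a$, gives $g_{\La\cap Q}(x,y)\le a^{-2}$ for $|x-y|\ge L/4$. By the strong Markov property, $g_{\La\cap Q}(x,y)\le g_{\La\cap Q(y,L/4)}(x,y)+a^{-2}\le2\de$ for $x\ne y$.
\end{proof}

\section{Inductive argument}\label{induction}
\begin{theorem}\label{thm:ind}
For $K$ large and all $k\in\mathcal K$, the cube $Q_{L_k}$ is $k$-good with probability at least $1-\pi_k$, where $\pi_k=\exp(-(\log L_{k'})^2)$.
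\end{theorem}

Proposition \ref{kirchhoff} cannot simply be iterated, because bad cubes occur with positive density. We shall resample the bad cubes and run the resampled system up to a much sparser level. There the true system differs from it by a matrix of comparatively small rank, which can be absorbed.

\subsection{Proof of Theorem \ref{thm:ind} in the case $k=0$}
The Fourier transform of $P=|S_0|^2$ is $\hat P(p)=\prod_jJ_0(2K\sin(p_j/2))$. Since $|J_0(t)|\le(1+t^2/C)^{-1/4}$, we have
$$1-|\hat P(p)|\ge\min(1,K^2|p|^2)/C,\qquad\int\frac{\hat P^2}{1-|\hat P|}\le C\Big(\frac{\log K}K\Big)^d .$$
Hence $\sum_{n\ge1}P^n(x,y)\le C(\log K/K)^{d/2}\le1/K$. This gives flatness and $c_x\ge1-1/K$. For the conducting property, take $\hat F=\hat f\,\1_{|p|\le K^{-2}}$. So all cubes are $0$-good.

\subsection{Resampling}
Assume the theorem for $k$, and write
$$j=k'-1,\quad L=L_k,\quad L'=L_{k'},\quad m=L^{2d},\quad I=m^4,$$
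$$n=\de_k^{-\kappa/2},\qquad J=\lceil2\log(1/\pi_{k'})\rceil .$$
Then $m\le\de_j^{-1/1000}$. Since $k'\le C(k+1)$, we have, uniformly in $k$ for $K$ large,
$$J\log L'\le b^{C(k+1)}(\log K)^3\le\sqrt n .$$
Call an event \emph{negligible} if its probability is at most $\exp(-n^{3/2})$. The proof of Lemma \ref{cycle} discards at most $e^n$ events, each of probability at most $e^{-n^2/4}$, so their union is negligible.

Let $\omega$ be the collection of all phases and marks. For $x\in L\Z^d\cap Q_{2L'}$, let $\mathcal B_x$ be the event that $Q(x,L)$ is not $k$-good. It depends on the phases and the marks of levels at most $k$ in $N_x=Q(x,3L)$. Only variables of these types are ever resampled.

Call $x$ \emph{dangerous} if, for some possibly empty union $U$ of sets $N_y$, resampling in $U$ produces $\mathcal B_x$ with conditional probability more than $\sqrt{\pi_k}$. There are boundedly many choices for $U\cap N_x$, so this has probability at most $C\sqrt{\pi_k}$. By finite range dependence,
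\begin{equation}\label{many}
\Pb(\text{more than $J$ dangerous points})\le(CL'^d\sqrt{\pi_k})^{J/C}\le e^{-J}.
\end{equation}

If there are at most $J$ dangerous points, we attach \emph{data} $(\rho,X,Y)$ to $\omega$ as follows.
\begin{itemize}
\item $\rho$ is the least integer in $[5L'/4,7L'/4]$ such that no dangerous point is within distance $a_j^2$ of the boundary of $Q_\rho$.
\item $X$ is the set of dangerous points in $Q_\rho$, and $A^\circ=\bigcup_{x\in X}Q(x,4L)$.
\item $Y$ is the set of points of $\La_{k'}$ within distance $Ia_j$ of $A^\circ$.
\end{itemize}
Let $A=A^\circ\cup Y$, and let $A_i$ be the $ia_j$-neighbourhood of $A$. As $\La_{k'}$ is $s_{k'}$-separated,
\begin{equation}\label{geometry}
|Y|\le J,\qquad|A|\le m,\qquad A_I\subset Q_\rho,\qquad A_I\cap\La_{k'}=Y .
\end{equation}
When $0\in\La_k$, let $c^{(k)}$ be the value of $c_0$ in the local network of level $k$ at $0$.

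\begin{lemma}\label{cycle}
Fix a possible value of the data, and obtain $\omega'$ from $\omega$ by resampling in $\bigcup_{x\in X}N_x$. Outside a negligible event, the following implication holds. Suppose that $\omega$ has these data, that $Y\subset\La_k(\omega')$, and that no $\mathcal B_x$ with $x\in Q_{\rho+2L}$ occurs for $\omega'$. Then $Q_{L'}$ is $k'$-good for $\omega$. If also $X=\emptyset$ and $0\in\La_{k'}$, then $c^{(k')}\ge(1-\de_k^{1/3})c^{(k)}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:ind} given Lemma \ref{cycle}]
Condition on an $\omega$ with the given data. The event $Y\subset\La_k(\omega')$ prescribes some of the resampled marks near each $y\in Y$, and has probability at least $a_k^{-J}$. Each $N_x$ is affected by at most one such $y$.

Given this event, each relevant $\mathcal B_x$ therefore occurs for $\omega'$ with probability at most $a_k\sqrt{\pi_k}$. Indeed, either $x$ is not dangerous, or $N_x$ is entirely resampled. So the hypotheses of Lemma \ref{cycle} hold with conditional probability at least $a_k^{-J}/2$.

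There are at most $(CL')^{2dJ+1}$ possible data. With \eqref{many}, the probability that $Q_{L'}$ is not good is at most
$$e^{-J}+2a_k^J(CL')^{2dJ+1}\exp(-n^{3/2})\le\pi_{k'}.\qedhere$$
\end{proof}

We prove Lemma \ref{cycle} in the next three subsections. The sets $\rho,X,Y,A$ are now deterministic, and both $\omega$ and $\omega'$ have the original product law. We do not condition on the event that $\omega$ has these data. We use only its consequence \eqref{geometry}, which concerns the marks. Thus the phases of open sites remain independent and uniform whenever we apply Proposition \ref{kirchhoff}.

We shall use the following \emph{stability property} twice. Let $i\in\{k,k'\}$. Suppose that a standard network of level $i$ is closed further, at sites at distance more than $a_i$ from a set $V\subset Q_{2L'}$ of open sites. By Lemma \ref{range}, \eqref{leak} and Markov's inequality, its entries on $V\times V$ change by at most $e^{-1/(4\de_i)}$, outside a negligible event. Suppose that one of the two networks is $\de_i$-flat on $V$, with $c\ge\exp(-\de_i^{-1/10})$. Then $\|g_V\|\le2\exp(\de_i^{-1/10})$. So the relative changes in $c$ and $\Lp_V$, and the absolute change in $g_V$, are at most $e^{-1/(8\de_i)}$.

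\subsection{The resampled system}
Let $B=Q_{\rho+4L}$. For $k\le i\le j$, let $S^{(i)}$ be the standard network of level $i$ for $\omega'$, with $B_l=B$ for $l\le k$ and $B_l=Q_\rho$ for $l>k$. Let $V_i=\La_i(\omega')\cap Q_\rho$. By Lemma \ref{range}, we may assume that $\tau_B(S^{(i)},a_i)\le e^{-1/\de_i}$.

Use the stability property to pass from the local networks to $S^{(k)}$, and apply Lemma \ref{glue} with $a=2a_k$. It follows that $(S^{(k)},V_k)$ is $4\de_k$-flat and $((1-1/a_k)\lambda_kK^2/4,a_k^{2b_1})$-conducting.

Now pass from $i$ to $i+1$. Lemma \ref{nash} gives $g_{V_i}(x,y)\le a_i^{-2}\le\de_i^2$ for distinct $x,y\in V_{i+1}$. By Proposition \ref{kirchhoff}(c), the pair $(S^{(i+1)},V_{i+1})$ is $\de_{i+1}$-flat. By (a) and (b), the $c_x$ and the first conducting parameter lose at most a factor $1-C\de_i^{2/5}$. The second conducting parameter doubles, and stays below $a_{i+1}$.

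\subsection{Restoring the original phases}
This step is empty if $X=\emptyset$. Write $\de=\de_j$, $a=a_j$, $\eps=\de^{0.94}$ and $\eta=e^{-m^2}$.

Let $T$ be the standard network of level $j$ with regions $B_l\setminus A$. It is the same for $\omega$ and $\omega'$. For $0\le i\le I$, obtain $T^i$ from $T$ by closing the open sites of $A_i\setminus A$. Let $O_i$ be its set of open sites outside $A$, and let $V^i=O_i\cap Q_\rho$. Closing $A\setminus Y$ in $T^i$ gives a network $S^i$ if we use the phases of $\omega'$, and a network $\hat S^i$ if we use those of $\omega$. Quantities with a hat refer to $\hat S^i$, and the others to $S^i$.

The network $S^i$ comes from $S^{(j)}$ by closing sites of $V_j$. By Proposition \ref{kirchhoff}, we may assume that $(S^i,V^i\cup Y)$ is $\de^{0.98}$-flat and $(\sigma,a)$-conducting. Here $\sigma$ and the $c_x$ have lost one more factor $1-\de^{2/5}$; in particular $c\ge e^{-m}$. By Lemmas \ref{holes} and \ref{range}, we may also assume that
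\begin{equation}\label{tails}
\tau_B(S^i,a^2)+\tau_B(\hat S^i,a^2)+\sum_{z\in A,\ x\notin A_{i+1}}|T^i_{xz}|^2\le e^{-1/\de}.
\end{equation}

\emph{Step 1: rough bounds.}
Let $R$ be a nonzero polynomial in at most $m$ phases, of degree at most one in each. Let $\|R\|$ be the largest modulus of a coefficient. Iterating $\E|\alpha+\beta w|^{-1/2}\le C\max(|\alpha|,|\beta|)^{-1/2}$ shows that $e^{-Cm}\le|R|/\|R\|\le2^m$ with probability at least $1-e^{-m}$.

Let $W$ and $\hat W$ be the diagonal matrices on $A$ which carry the two sets of phases on $A\setminus Y$ and vanish on $Y$. Given $T^i$, each entry of $S^i$ is a ratio of two such polynomials in $W$, with denominator $\det(1-WT^i_{AA})$. The corresponding entry of $\hat S^i$ is the same ratio evaluated at $\hat W$. Apply the preceding bound to the entries in $Y\times B$. By \eqref{flat} and \eqref{tails}, we may assume that
\begin{equation}\label{rough}
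\|(1-WT^i_{AA})^{-1}\|+\|(1-\hat WT^i_{AA})^{-1}\|\le e^{Cm},\qquad\hat c_y\ge e^{-Cm}\quad(y\in Y).
\end{equation}

Put $E_i=T^i_{O_iA}(1-WT^i_{AA})^{-1}$. The resolvent identity $\hat\Gamma-\Gamma=\Gamma(\hat W-W)\hat\Gamma$ gives
\begin{equation}\label{rank}
\Delta:=(\hat S^i-S^i)_{O_iO_i}=E_iR_iE_i^{\mathsf T},\qquad\hat S^i_{O_i,y}=E_iv_y\quad(y\in Y),
\end{equation}
for a matrix $R_i$ and vectors $v_y$. The norms of $E_i$, $R_i$ and $v_y$ are at most $e^{Cm}$.

\emph{Step 2: the range of $E_i$ spreads out.}
We claim that, outside a negligible event, there is $i\le I$ such that
\begin{equation}\label{spread}
|(E_iv)_x|^2\le\eps\,c_x\big(\|E_iv\|^2+\eta^2\|v\|^2\big)\qquad(x\in V^i,\ v\in\mathbb C^A).
\end{equation}

Let $\mathcal F_i$ be generated by all the marks and by the phases used in $S^i$. Call $i$ \emph{regular} if $(S^i,V^i\cup Y)$ is $\de^{0.98}$-flat with $c\ge e^{-m}$, if $\|E_i\|\le e^{Cm}$, and if the rows of $E_i$ outside $A_{i+1}$ form a matrix of norm at most $\eta^2$. This is $\mathcal F_i$-measurable, and holds for all $i$ outside the events already discarded.

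Condition on $\mathcal F_i$, with $i$ regular, and let $G_i=E_i^*E_i+\eta^2$. By \eqref{update}, the columns of $E_i$ evolve like the vector $u$ in Proposition \ref{kirchhoff}, with the coordinates in $Y$ discarded. So $\E G_{i+1}\preceq G_i$. Apply (d) to $E_iv$, for each $v$ in a $G_i$-orthonormal basis. With probability at least $3/4$,
\begin{equation}\label{old}
|(E_{i+1}v)_x|^2\le\tfrac14\eps\,c_x\lan v,G_iv\ran\qquad(x\in V^{i+1},\ v\in\mathbb C^A).
\end{equation}
Let $H=G_i^{-1/2}G_{i+1}G_i^{-1/2}$. Call the step a \emph{success} if \eqref{old} holds and $H\succeq1/4$. A success implies \eqref{spread} for $i+1$.

Let $h_1,\dots,h_l$ be the eigenvalues of $H$, where $l=|A|$. Then
$$(\det H)^{1/(2l)}\le\frac1l\sum_r\sqrt{h_r}=\frac1{2l}\sum_r\Big(1+h_r-(1-\sqrt{h_r})^2\Big).$$
If $H\succeq1/4$ has probability at most $1/2$, the mean of the left side is at most $1-1/(16m)$. Otherwise the mean is at most $1$, success has probability at least $1/4$, and the left side is at least $1/2$ on success. In both cases
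$$\E\big[(\det H)^{1/(2l)}\,\1_{\rm failure}\mid\mathcal F_i\big]\le1-\frac1{16m}.$$
We always have $(\det G_i)^{1/(2l)}\ge\eta$. So the probability of $I$ consecutive regular failures is at most $\eta^{-1}e^{Cm}e^{-I/(16m)}\le e^{-m}$. This proves the claim.

\emph{Step 3: the original system is flat and conducting.}
Fix $i$ as in \eqref{spread}, and let $x,x'\in V^i$ and $y\in Y$. By unitarity $\|\Delta\|\le2$, and $\Delta$ is symmetric of rank at most $m$. Apply \eqref{spread} and \eqref{rank}, first to $\Delta v$ for unit vectors $v$, and then to the columns of $\Delta$ and of $\hat S^i$. With $\mu_x=\|\Delta\1_x\|^2$, we obtain
\begin{equation}\label{small}
\mu_x\le5\eps c_x,\qquad\sum\mu\le4m,\qquad|\Delta_{xx'}|^2\le\eps c_xc_{x'},\qquad\hat P_{xy}\le2\eps c_x\hat c_y .
\end{equation}
Distinct points of $Y$ are more than $a^2$ apart, so their entries are controlled by \eqref{tails} and \eqref{rough}. It follows that $\hat c_x=(1+O(\sqrt\eps))c_x$ on $V^i$, and that $\hat P_{uv}\le C\eps\hat c_u\hat c_v$ for all distinct $u,v\in V^i\cup Y$.

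Let $f$ be supported in $V^i\cup Y$, and put $f^\circ=f\1_{V^i}$. By the triangle inequality in $\ell^2$,
$$\En(f^\circ)^{1/2}\le\hat\En(f)^{1/2}+\Big(\sum_{x\in V^i}\Big(2\mu_x+\sum_{y\in Y}P_{xy}\Big)f_x^2\Big)^{1/2}.$$
By \eqref{hardy}, \eqref{flat} and \eqref{small}, the last sum is at most $\de^{0.9}\En(f^\circ)$. Hence $\En(f^\circ)\le(1+\de^{2/5})\hat\En(f)$. For $y\in Y$, at least half of $\hat c_y$ is carried by $O_i$. Using \eqref{hardy} again,
$$\hat c_yf_y^2\le4\sum_{x\in O_i}\hat P_{xy}\big((f_x-f_y)^2+f_x^2\big)\le C\hat\En(f).$$
Take the function $F$ associated with $f^\circ$, and note that $F_y^2\le C\|\nabla F\|_2^2$. We conclude that $(\hat S^i,V^i\cup Y)$ is $((1-2\de^{2/5})\sigma,a^2)$-conducting.

Finally let $u\in V^i\cup Y$. Since $\hat p_u\le C\eps\hat c$, the flatness of $S^i$ and the last two bounds give
$$|\lan\hat p_u,f\ran|\le(C\eps\En(f^\circ))^{1/2}+Cm\eps\,\hat\En(f)^{1/2}\le(C\eps\hat\En(f))^{1/2}.$$
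This means that $\lan\hat p_u,\hat g\hat p_u\ran\le C\eps$. By \eqref{gexp}, the pair $(\hat S^i,V^i\cup Y)$ is $\de^{0.9}$-flat.

\subsection{End of the proof of Lemma \ref{cycle}}
In $\hat S^i$, close the open sites of $Q_\rho\setminus\La_{k'}$. By \eqref{geometry}, the result is a standard network of level $k'$ for $\omega$, and it does not depend on $i$. Apply Lemma \ref{nash} with parameter $a_j^2$, and then Proposition \ref{kirchhoff} with parameter $\de_j^{0.9}$, taking a union bound over $i$. The off-diagonal Green function on $\La_{k'}\cap Q_\rho$ is at most
$$\de_j^{-1/100}a_j^{-4}+\de_j^{1.26}\le\de_{k'}/2 .$$

Now pass to the local network at $0$ by the stability property. The first conducting parameter, and the $c_x$ for $x\notin A_I$, have lost in total at most a factor $1-\de_k^{1/3}$. All the $c_x$ are at least $e^{-Cm}\ge\exp(-\de_{k'}^{-1/10})$. This gives conditions (1) and (2) of Definition \ref{def:good}, and the last assertion of the lemma.

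For condition (3), take a cube of radius $a_{k'}$ in $Q_{L'}$. It contains at least $a_{k'}^2$ sites of $V_k\setminus A_I$ which are $3s_{k'}$-separated and are supplied by condition (3) at level $k$. They can be chosen without looking at marks of levels above $k$. They then belong to $\La_{k'}$ independently, each with probability at least $1/a_{k'}$. So one of them does, except with probability $e^{-a_{k'}}$. \qed

\subsection{Proof of Theorem \ref{thm:sigma}}
Fix a nonzero smooth function $\phi$ supported in $(-\frac12,\frac12)^d$, and let $f=\phi(\cdot/L)$. Let $\En_r$ be the energy in $S_0(rw)$. By translation invariance and cubic symmetry, for fixed $r$,
\begin{equation}\label{limit}
\E\En_r(f)/\|\nabla f\|_2^2\longrightarrow\sigma(r)\qquad(L\to\infty).
\end{equation}
The circular means of a superharmonic function on the disc are nonincreasing, and concave in the logarithm of the radius.

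{\bf(i)} Increase the moduli from $r$ to $r'<1$ one site at a time, and use Lemma \ref{wardp}. The matrices converge strongly, so $\E\En_{r'}(f)\le\E\En_r(f)$. Now apply \eqref{limit}.

{\bf(ii)} Fix $0<r<1$, and let $k\to\infty$ in $\mathcal K$. Put $L=L_k$ and $r_k=r^{1/\theta_k}$, so that $r_k\to0$. In $Q_{2L}$, replace the modulus $r$ by $r_k$ at the marks of level $k$, and by $1$ elsewhere. By concavity, this does not increase the mean energy. Neither does raising the modulus to $1$ at the marks outside $\La_k$.

The resulting matrix is $S(w)$, where $S$ is the local network at $0$ and $|w|=r_k$ at its open sites in $Q_{2L}$. By Lemma \ref{ward}, Jensen's inequality and Lemma \ref{range},
$$\E\En_r(f)\ge(1-r_k^2)^2\,\E\En_S(f)-o(1).$$

Suppose that $Q_L$ is $k$-good, and put $\sigma_k=\lambda_kK^2/4$. If $\En_S(f)\le\sigma_k\|\nabla f\|_2^2$, then the associated function $F$ satisfies $\|\nabla F\|_2^2=O(L^{d-2})$. Condition (3) and the Poincar\'e inequality in cubes of radius $a_k$ give $\sum_{Q_{3L/4}}(F-f)^2=O(a_k^{d+2}L^{d-2})$. The discrete Laplacian of $f$ has norm $O(L^{d/2-2})$, so summation by parts gives
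$$\|\nabla F\|_2^2\ge\|\nabla f\|_2^2-O(a_k^{d}L^{d-3})=(1-o(1))\|\nabla f\|_2^2 .$$
In either case $\En_S(f)\ge(1-o(1))\sigma_k\|\nabla f\|_2^2$. Theorem \ref{thm:ind} and \eqref{limit} give (ii).

{\bf(iii)} Let $\Pb^0$ be the law in which the marks of each level are conditioned to keep the origin. On the phases and the marks of levels at most $k$, its density is at most $a_k$. We apply Lemma \ref{cycle} with $X=\emptyset$. The $\Pb^0$-probability that $c^{(k)}=0$ or $c^{(k')}<(1-\de_k^{1/3})c^{(k)}$ is at most $a_{k'}(CL_{k'}^d\sqrt{\pi_k}+\exp(-n^{3/2}))$, which is summable along $\mathcal K$. So $c^{(\infty)}:=\liminf c^{(k)}>0$, $\Pb^0$-a.s.

Fix $w_0=0$. By Lemma \ref{wardp} with $f=\1_0$, the function $(1-|\Gamma_{00}|^2)^\eps$ is superharmonic in each other coordinate, for $0<\eps\le1$. Change the moduli as in (ii), under $\Pb^0$. In the resulting matrix $S(w)$, unitarity and Lemma \ref{ward} give
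$$\E\big[|\Gamma_{00}(w)-S_{00}|^2\mid S\big]\le(1-r_k^2)^{-1}-1+\tau_{Q_{2L}}(S,a_k),$$
whose $\Pb^0$-mean tends to $0$. By Fatou's lemma, $\E(1-|\gamma(r)|^2)^\eps\ge\E^0(c^{(\infty)})^\eps$ for every $r$. Now let $\eps\downarrow0$. \qed

\section{Proof of the Ward identities: Lemmas \ref{ward} and \ref{wardp}}\label{sec:ward}
\begin{proof}[Proof of Lemma \ref{ward}]
The matrix $\Gamma=(S^{-1}-W)^{-1}$ is symmetric. Given $v$, the vector $\psi=\Gamma\Theta v$ solves $\psi=S(W\psi+\Theta v)$, so $\|\psi\|=\|W\psi+\Theta v\|$. On the other hand, a site by site computation gives
$$\|W\psi+\Theta v\|^2+\|\Theta\psi-\overline Wv\|^2=\|\psi\|^2+\|v\|^2.$$
So $S(w)$ is a symmetric isometry, hence unitary. In particular, if $|w_x|,|w_y|<1$, then $z\mapsto\Gamma_{xy}(zw)$ is a bounded analytic function on the disc. Averaging over a common rotation of the phases gives its value $S_{xy}$ at $0$. The left side of \eqref{leak} therefore equals $\E\sum_{x\notin Z}P'_{xy}-\sum_{x\notin Z}P_{xy}=\sum_{z\in Z}P_{zy}$.
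\end{proof}

\begin{proof}[Proof of Lemma \ref{wardp}]
Let $S$ now denote the unitary matrix obtained with $w_z=0$. If $c_z=0$, the energy does not depend on $w_z$. Otherwise put
\begin{equation}\label{vz}
v_z(f)=\sum_{x\ne z}P_{zx}|f_x-\lan p_z,f\ran|^2\ \le\ e_z(f):=\sum_xP_{zx}|f_x-f_z|^2 .
\end{equation}
Set $w_z=w$. By \eqref{update}, $P_{xy}$ becomes $|S_{xy}+\zeta S_{xz}S_{zy}|^2$ for $x,y\ne z$, while $P_{xz}$ is multiplied by
\begin{equation}\label{poisson}
\frac{1-|w|^2}{|1-wS_{zz}|^2}=1+2\Re(S_{zz}\zeta)-c_z|\zeta|^2 .
\end{equation}
The energy is thus $\En(f)+\Re(\alpha\zeta)-c_z|\zeta|^2(e_z(f)-v_z(f))$ for some constant $\alpha$. It remains to note that $\zeta$ is analytic in a neighbourhood of the closed disc.
\end{proof}

\section{Proof of Proposition \ref{kirchhoff}}\label{sec:kir}
In this section $n=\de^{-\kappa}$ and $\de_*=n^5\de$. We write $X\lesssim Y$ if $X\le n^CY$ for an absolute constant $C$ independent of $\kappa$. At the end we choose $\kappa$ so small that all these factors are at most $\de^{-1/1000}$.

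We close the sites of $Z$ in a uniformly random order, and denote initial values by $c^\circ$. We stop as soon as the current pair fails to be $\de_*$-flat, or $|c_x/c^\circ_x-1|>n^5\de^{1/2}$ for some remaining $x\in V$.

Let $X_z$ be the increment of a quantity when $z$ is the next site closed, and let $\E$ average over $w_z$. We say that the increment has \emph{order $\beta$} if, before stopping,
$$|X_z|\le\beta,\qquad\sum_z|\E X_z|\le\beta,\qquad\sum_z\E|X_z|^2\le\beta^2 .$$
This holds in particular if $|X_z|\le\beta$ and $\sum_z\E|X_z|\le\beta$. Since $z$ is uniform among the remaining sites, the total drift is then at most $(1+n)\beta$, and the total predictable variation is at most $(1+n)\beta^2$. By Freedman's inequality \cite{freedman}, all partial sums are at most $Cn^2\beta$, except with probability $Ce^{-n^2/4}$. We shall use $O(|V|^2)$ bounds of this type, so their total failure probability is less than $e^{-n}$.

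\subsection{Closing one site}
Write $s_x=S_{xz}$ for $x\ne z$, and $\xi=c_z|\zeta|^2$. By analyticity and \eqref{poisson},
$$\E\zeta=\E\zeta^2=0,\qquad\E\xi=1,\qquad|\zeta|\le2/c_z .$$
The new Laplacian is $\Lp'=\Lp^z+N$, where $\Lp^z$ is the Schur complement of $\Lp$ obtained by eliminating $z$, and
\begin{align*}
\lan f,Nf'\ran={}&-2\Re\Big(\zeta\sum_{x,y\ne z}f_xs_x\overline{S_{xy}}s_yf'_y\Big)\\
&-(\xi-1)c_z\lan p_z,f\ran\lan p_z,f'\ran .
\end{align*}
So $\E N=0$. The inverse of $\Lp^z$ is the restriction of $g$, and we write $\|\nu\|_g^2=\lan\nu,g\nu\ran$.

The form above makes sense for bounded real $f,f'$ on $\La\setminus\{z\}$. It vanishes when either function is constant, because the new matrix is unitary. Subtracting the $p_z$-means and using $\|S\|\le1$, we get
\begin{equation}\label{noise}
|\lan f,Nf'\ran|\le2|\zeta|\sqrt{v_z(f)v_z(f')},\qquad\sum_zv_z(f)\le2\En(f),
\end{equation}
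with $v_z$ as in \eqref{vz}. For $x\ne z$ we have $\sum_{y\ne z}g(x,y)P_{yz}=c_zg(x,z)$. So \eqref{hardy}, applied to $\Lp^z$, gives $v_z(f)\le\de_*c_z\lan f,\Lp^zf\ran$. Therefore
\begin{equation}\label{lever}
\pm N\preceq4\de_*\Lp^z,\qquad\|Nf\|_g^2\le4\xi\de_*v_z(f).
\end{equation}
In particular $\Lp'$ is invertible. These estimates also hold when $V$ is replaced by a subset containing $z$.

\subsection{Proof of (a) and (b)}
We have $c'_x=1-|S_{xx}+\zeta s_x^2|^2$ and $P_{xz}\le\de_*c_xc_z$. So the increment of $c_x$ has order $C\de_*^{1/2}c^\circ_x$. This shows that the second stopping condition is not met, and gives (a).

Let $H$ be the Schur complement of the current Laplacian onto $V'$, and let $h$ be the harmonic extension from $V'$. The increment of $H$ is
$$h^{\mathsf T}Nh-(Nh)^{\mathsf T}\tilde g\,(Nh),$$
where $\tilde g\preceq2g$ is the Green function of the new network killed on $V'$. By \eqref{lever}, this increment lies between $\pm C\de_*H$. By \eqref{noise} and \eqref{lever}, $\sum_z\E(Nh)^{\mathsf T}g(Nh)\preceq8\de_*H$. Also $hH^{-1}h^{\mathsf T}\preceq g$.

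Let $H_0$ be the initial value. As long as $H_0/2\preceq H\preceq2H_0$, the matrix $H_0^{-1/2}HH_0^{-1/2}$ thus has jumps, total drift and total predictable variation all of norm $\lesssim\de$. The matrix Freedman inequality \cite{tropp} states that a symmetric matrix martingale of dimension $l$, with jumps at most $R$ and predictable variation at most $v$ in norm, reaches norm $t$ with probability at most $2l\exp(-t^2/(2v+2Rt/3))$. Hence $\|H_0^{-1/2}HH_0^{-1/2}-1\|\lesssim\de^{1/2}$, except with probability $e^{-n^2/4}$. This gives (b), once we know that flatness does not fail.

\subsection{An almost conserved quantity}
Fix $x\ne y$ in $V$, and follow the process as long as both are open. In this subsection and the next, $g$ is the Green function on the remaining sites of $V\setminus\{x,y\}$, and vectors are restricted to these sites. Put
$$\alpha_b=S_{xb}/\sqrt{c^\circ_x},\qquad\beta_b=S_{yb}/\sqrt{c^\circ_y}.$$
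Let $u$ be one of the vectors $\alpha$, $\beta$ or $\alpha+i^l\beta$ with $0\le l\le3$, and let $q=|u|^2$. Then $q_b\lesssim\de c_b$ and $\sum q\lesssim1$. Closing $z$ replaces $u_b$ by $u_b+\zeta u_zs_b$. Define
$$\mathcal H(u)=\lan q,gq\ran-\frac12\sum_b\frac{q_b^2}{c_b^\circ}.$$

\begin{lemma}\label{conserved}
The increment of $\mathcal H(u)$, plus $q_z^2/(2c_z)$, has order $\lesssim\de^{3/2}$.
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to terms of order $\lesssim\de^{3/2}$. Note that $\xi q_z\lesssim\de$ and $\sum_z\E\xi q_z\lesssim1$. First, let $v$ be a vector which does not depend on $z$ and satisfies $|v_b|\lesssim\de|u_b|$. Then
\begin{equation}\label{linear}
\zeta u_z\sum_{b\ne z}s_bv_b\approx0 .
\end{equation}
Indeed, this term is centred and $\lesssim\de^{3/2}$. By unitarity, its variances sum to
$$\sum_z\frac{q_z}{c_z}|(Sv)_z-S_{zz}v_z|^2\lesssim\de\|v\|^2\lesssim\de^3 .$$

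Off $z$, write $q'=\bar q+\nu+\mu$, where
$$\bar q=q+q_zp_z,\qquad\nu_b=2\Re(\zeta u_zs_b\bar u_b),\qquad\mu=(\xi-1)q_zp_z .$$
Let $F=gq$. Then $0\le F\lesssim\de$, $\En(F)\lesssim\de$ and $v_z(F)\lesssim\de^2c_z$. Moreover $\Lp^zF=\bar q$ and $\lan\bar q,F\ran=\lan q,gq\ran-q_z^2/c_z$. With $r=\nu+\mu-NF$ we have $q'=\Lp'F+r$, and so
\begin{equation}\label{expand}
\lan q',g'q'\ran-\lan q,gq\ran=-\frac{q_z^2}{c_z}+2\lan F,\nu\ran+2\lan F,\mu\ran-\lan F,NF\ran+\lan r,g'r\ran .
\end{equation}
By \eqref{linear}, $\lan F,\nu\ran\approx0$. The next two terms are centred and $\lesssim\de^2$, and their absolute means sum to $\lesssim\de$. So they are $\approx0$ as well.

For the last term, \eqref{flat} and \eqref{lever} give
$$\|\nu\|_g^2+\sum_b\frac{\nu_b^2}{c_b}\lesssim\de\,\xi q_z,\qquad\|\mu-NF\|_g^2\lesssim\de^2(\xi+1)q_z+\de\,\xi v_z(F).$$
These two quantities are $\lesssim\de^2$ and $\lesssim\de^3$ respectively, and their means sum to $\lesssim\de$ and $\lesssim\de^2$. By \eqref{lever} and the Cauchy--Schwarz inequality, $\lan r,g'r\ran\approx\|\nu\|_g^2$.

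Next, we have $\|\nu\|_g^2-\sum\nu_b^2/c_b=\lan\nu,g\tilde\nu\ran$, where $\tilde\nu=\sum_b\nu_bp_b$. The matrix $G_{ab}=u_a\lan p_a,gp_b\ran\bar u_b$ is positive semidefinite, does not depend on $z$, and has trace $\lesssim\de$. As $z$ varies, the vectors $s$ are columns of a matrix of norm at most $2$. Hence $\|\tilde\nu\|_g^2\lesssim\de^2$ and
$$\sum_z\E\|\tilde\nu\|_g^2\le4\sum_z\frac{q_z}{c_z}\lan s,Gs\ran\lesssim\de\operatorname{Tr}G\lesssim\de^2 .$$
Another use of the Cauchy--Schwarz inequality shows that $\lan\nu,g\tilde\nu\ran\approx0$. So
\begin{equation}\label{first}
\lan q',g'q'\ran-\lan q,gq\ran\approx-\frac{q_z^2}{c_z}+\sum_b\frac{\nu_b^2}{c_b}.
\end{equation}

For the diagonal part, expand $q_b'^2=(q_b+\nu_b+\xi q_zp_z(b))^2$. The term $\sum q_b\nu_b/c_b^\circ$ is of the form \eqref{linear}. The terms containing $\nu_bp_z(b)$ or $p_z(b)^2$ are $\lesssim\de^{3/2}\xi q_z$. The remaining terms have absolute means summing to $\lesssim\de$, so we may replace $c^\circ$ by $c$ in them. The increment of $\sum q_b^2/c^\circ_b$ is therefore
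\begin{equation}\label{second}
\approx-\frac{q_z^2}{c_z}+\sum_b\frac{\nu_b^2+2\xi q_zp_z(b)q_b}{c_b}.
\end{equation}
By \eqref{first} and \eqref{second}, the quantity in the lemma is
$$\approx\frac12\sum_b\frac{\nu_b^2-2\xi q_zp_z(b)q_b}{c_b}=\Re\Big(\zeta^2u_z^2\sum_b\frac{s_b^2\bar u_b^2}{c_b}\Big).$$
This is centred and $\lesssim\de\,\xi q_z$, so it is $\approx0$.
\end{proof}

\subsection{Proof of (c)}
Average Lemma \ref{conserved} over the four vectors $\alpha+i^l\beta$, and subtract the results for $\alpha$ and $\beta$. We find that $\tilde{\mathcal H}+2\mathcal A$ differs from its initial value by $\lesssim\de^{3/2}$, where
$$\tilde{\mathcal H}=\sum_{a,b}\Big(g(a,b)-\frac{\1_{a=b}}{2c^\circ_b}\Big)|\alpha_a\beta_b+\beta_a\alpha_b|^2,\qquad\mathcal A=\sum_{z\ \rm closed}\frac{P_{xz}P_{zy}}{c_zc^\circ_xc^\circ_y}.$$
Each term of $\mathcal A$ is evaluated just before $z$ is closed.

Let $\mathcal B=\lan|\alpha|^2,g|\beta|^2\ran$ and $\mathcal D=\sum|\alpha_b\beta_b|^2/c_b^\circ$. Then $\tilde{\mathcal H}=2\mathcal B+2\|\alpha\bar\beta\|_g^2-2\mathcal D$. The entries of $g$ are nonnegative, $g(b,b)\ge1/c_b$, and $g\succeq\operatorname{diag}(1/(2c))$. It follows that $\mathcal B/2\le\tilde{\mathcal H}\le4\mathcal B$. Let $g^\circ$ be the initial value of $g_V(x,y)$. By \eqref{gexp}, initially $\mathcal B\le g^\circ$. So at all times up to stopping,
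$$\mathcal A+\mathcal B\le v:=Cg^\circ+n^C\de^{3/2}.$$

Reveal each site $z$ before its phase. Then $S_{xy}/\sqrt{c^\circ_xc^\circ_y}$ is a martingale with jumps at most $C\de_*\le\sqrt v$ and with predictable variation $\mathcal A$. Freedman's inequality gives $P_{xy}\le Cn^4v\,c^\circ_xc^\circ_y$.

Consider the Schur complement of $\Lp_V$ onto $\{x,y\}$. Its off-diagonal entry is $-(P_{xy}+c_x^\circ c_y^\circ\mathcal B)$. We have $\mathcal H(u)\ge\lan q,gq\ran/3$, so Lemma \ref{conserved} for $\alpha$ and $\beta$ shows that its diagonal entries are $c_x$ and $c_y$ up to relative errors $\lesssim\de$. Inverting this matrix, we get
$$g_V(x,y)\le Cn^4g^\circ+n^C\de^{3/2}<\de_* .$$
This holds for all pairs, at all times up to and including the stopping time. So the process is not stopped, and (a), (b) and (c) are proved.

\subsection{Proof of (d)}
Since $\E\zeta=0$ and $\E\xi=1$, the process $\|u\|^2$ is a martingale. So $\mathcal U=\sum_{z\ \rm closed}(1+\xi)|u_z|^2$ has mean at most $2(1+n)\|u\|^2$. It is therefore $\lesssim\de^{-1/100}\|u\|^2$ with probability at least $1-\de^{1/100}/2$.

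For $x\in V'$, the martingale $u_x$ has increments $\zeta u_zS_{zx}$. Before stopping, the sum of its quadratic and predictable variations is at most $2\de_*c^\circ_x\,\mathcal U$. For a real square integrable martingale $M$ started at $0$, \cite[Theorem 2.1]{bt} states that
$$\Pb\big(|M|\ge t,\ [M]+\lan M\ran\le v\big)\le2e^{-t^2/(2v)}.$$
Apply this to the real and imaginary parts with $t=n\sqrt v$, and take a union bound over $x$. We obtain $|u'_x-u_x|^2\lesssim\de^{0.99}c^\circ_x\|u\|^2$, which gives (d). \qed

\end{document}
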